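\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{The connectivity threshold for circular flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c(p)$ be the least integer such that every $c(p)$-edge-connected graph has a circular $(2+1/p)$-flow. Jaeger conjectured that $c(p)=4p$. Lov\'asz, Thomassen, Wu, and Zhang proved that $c(p)\leq 6p$, and Han, Li, Wu, and Zhang disproved the conjecture by showing that $c(p)\geq 4p+2$ for $p\geq 5$. We prove that $c(p)\leq 4p+2$ for every $p$, which determines $c(p)$ for all $p\geq 5$. It also follows that planar graphs of odd girth at least $4p+3$ map homomorphically to the cycle of length $2p+1$. We regard the flows on a graph as a subtorus of $(\R/\Z)^n$ and bound its distance from $(1/2,\ldots,1/2)$ with a quantitative Kronecker theorem.
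\end{abstract}

\maketitle

\section{Introduction}

\subsection{Circular flows}

Let $G=(V,E)$ be a finite graph, with loops and parallel edges allowed, and let $r\geq 2$ be a real number. A \emph{circular $r$-flow} on $G$ is an orientation together with an assignment of values in $[1,r-1]$ to the edges such that inflow equals outflow at every vertex. The \emph{circular flow number} $\phi(G)$, introduced by Goddyn, Tarsi, and Zhang \cite{GTZ}, is the least $r$ for which such a flow exists.

The values $r=2+1/p$, for natural numbers $p$, have a combinatorial meaning. A graph has a circular $(2+1/p)$-flow exactly when it has a \emph{modulo $(2p+1)$-orientation}, that is, an orientation in which the out-degree and in-degree of each vertex are congruent modulo $2p+1$. In the early 1980s, Jaeger proposed that high edge-connectivity forces such an orientation.

\begin{conjecture}[Circular Flow Conjecture \cite{jaeger84}]\label{conj:jaeger}
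Every $4p$-edge-connected graph has a circular $(2+1/p)$-flow.
\end{conjecture}

The case $p=1$ is Tutte's $3$-Flow Conjecture, and the case $p=2$ implies his $5$-Flow Conjecture.

\subsection{The connectivity threshold}

Write $c(p)$ for the least integer such that every $c(p)$-edge-connected graph has a circular $(2+1/p)$-flow. Even the finiteness of $c(p)$ was unknown until Thomassen \cite{thomassen} proved a quadratic upper bound in 2012. Lov\'asz, Thomassen, Wu, and Zhang \cite{LTWZ} then showed that $c(p)\leq 6p$. Li, Wu, and Zhang \cite{LWZ} later treated intermediate values of $r$, again with leading constant $6$, and we know of no general improvement on this constant. In the other direction, Conjecture~\ref{conj:jaeger} turned out to be false.

\begin{theorem}[Han, Li, Wu, and Zhang \cite{HLWZ}]\label{thm:HLWZ}
For each $p\geq 3$ there is a $4p$-edge-connected graph with no modulo $(2p+1)$-orientation. For each $p\geq 5$ there is a $(4p+1)$-edge-connected graph with no modulo $(2p+1)$-orientation.
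\end{theorem}

Thus $4p+2\leq c(p)\leq 6p$ for $p\geq 5$, and the counterexamples left behind the following question.

\begin{problem}\label{prob:threshold}
What is $c(p)$? In particular, is Jaeger's prediction correct up to lower-order terms?
\end{problem}

We will answer the second question affirmatively and the first for every $p\geq 5$. Our argument is geometric, so we begin by rephrasing the problem.

\subsection{Flows, view-obstruction, and subtori}\label{sec:view}

Let $\pi:\R^n\to(\R/\Z)^n$ be the quotient map. A subspace $W\subseteq\R^n$ is \emph{rational} if it is spanned by integer vectors, and then $T=\pi(W)$ is a closed subtorus. Following Giri and Kravitz \cite{GK}, we write $D(T)$ for the $L^\infty$-distance between $T$ and $(1/2,\ldots,1/2)$. Bounding $D(T)$ for $1$-dimensional $T$ is the Lonely Runner Problem, whose connection with flows goes back to Bienia, Goddyn, Gvozdjak, Seb\H{o}, and Tarsi \cite{BGGST}.

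Fix a reference orientation of $G$. For $f\in\R^E$, let $\partial f(v)$ be the sum of $f$ over the edges leaving $v$ minus the sum over the edges entering $v$. The kernel of $\partial$ is rational, and its image $T_G\subseteq(\R/\Z)^E$ satisfies
$$D(T_G)=1/2-1/\phi(G)$$
(see Lemma~\ref{lem:dictionary}). So a graph has a small circular flow number when the subtorus $T_G$ passes close to the center.

Our argument resembles that of \cite{GK} in controlling $D$ on subtori of any dimension through the orthogonal projection of $\Z^n$ to $W^\perp$. A short nonzero vector in this projected lattice means that two sheets of $T$ lie close together, so that $T$ is nearly dense in a larger subtorus. Giri and Kravitz find such vectors one at a time and obtain a quantitative Kronecker theorem \cite[Section 4]{GK}.

Their constants depend on $n$, which for us is the unbounded number of edges. We use the projections of all $n$ coordinate vectors $e_1,\ldots,e_n$ at once, and we choose the inner product so that all of these projections are short. Say that $B\subseteq\{1,\ldots,n\}$ is a \emph{base for $W$} if the vectors $e_i$ with $i\in B$ map to a basis of $\R^n/W$.

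\begin{theorem}\label{thm:kronecker}
Let $W\subseteq\R^n$ be a rational subspace, and let $t$ be a convex combination of the indicator vectors of the bases for $W$. Then for every $x\in\R^n$ there is some $y\in\R^n$ with
$$x-y\in W+\Z^n\qquad\text{and}\qquad |y_i|\leq t_i/2\quad\text{for all } i.$$
In particular, $D(\pi(W))\leq\frac12\max_i t_i$.
\end{theorem}

For a connected graph, the bases for $\ker\partial$ are the spanning trees. Theorem~\ref{thm:kronecker} therefore converts a packing of spanning trees into a flow.

\subsection{Main result}

For $S\subseteq V$, let $d(S)$ be the number of edges with exactly one end in $S$. These edges form an \emph{odd cut} if $d(S)$ is odd. Only the odd cuts enter our main result.

\begin{theorem}\label{thm:main}
Let $\lambda\geq 3$ be odd, and let $G$ be a graph on $N\geq 2$ vertices in which every odd cut has at least $\lambda$ edges. Then
$$\phi(G)\leq\frac{2\lambda N}{(\lambda-2)N+2}<2+\frac{4}{\lambda-2}.$$
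In particular, every $(4p+2)$-edge-connected graph has a circular $(2+1/p)$-flow, and
$$c(p)=4p+2\qquad\text{for all } p\geq 5.$$
\end{theorem}

The first inequality is an equality for the complete graph $K_{\lambda+1}$. Small values of $\lambda$ are already of interest. The case $\lambda=3$ gives a new proof of Seymour's theorem \cite{seymour} that bridgeless graphs have $\phi\leq 6$. The case $\lambda=5$ shows that $4$-edge-connected graphs have $\phi<10/3$, where Jaeger's classical bound \cite{jaeger79} is $4$. The case $\lambda=7$ shows that $6$-edge-connected graphs have $\phi<14/5$. This confirms the conjecture of Li, Thomassen, Wu, and Zhang \cite{LiTWZ} that such graphs have $\phi<3$, which they proved for $8$-edge-connected graphs.

\subsection{Orientations and colorings}

Since Theorem~\ref{thm:kronecker} applies to every point $x$, it also lets us prescribe out-degrees.

\begin{theorem}\label{thm:orient}
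Let $k\geq 2$, and let $G$ be a graph with $k$ edge-disjoint spanning trees (for instance, a $2k$-edge-connected graph). If $\beta:V\to\Z$ satisfies $\sum_v\beta(v)\equiv|E|\pmod k$, then $G$ has an orientation in which each vertex $v$ has out-degree congruent to $\beta(v)$ modulo $k$.
\end{theorem}

For odd $k$, the number of trees cannot be reduced. The connectivity required in \cite{LTWZ} for odd $k$ is $3k-3$, and Han, Lai, and Li \cite{HLL} proved the case $k=3$ with four trees.

There is a dual statement about colorings. The \emph{circular chromatic number} $\chi_c(G)$ of a loopless graph is the least $r\geq 2$ for which some map $V\to\R/\Z$ sends adjacent vertices to points at distance at least $1/r$. It is at most $2+1/p$ exactly when $G$ has a homomorphism to the cycle $C_{2p+1}$. The \emph{fractional arboricity} $\gamma(G)$ is the maximum of $e(U)/(|U|-1)$ over sets $U$ of at least two vertices, where $e(U)$ counts the edges with both ends in $U$.

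\begin{theorem}\label{thm:color}
Let $G$ be a loopless graph with at least one edge. Then $\chi_c(G)\leq 2\gamma(G)$. If $G$ is planar and has no odd cycle shorter than $4p+3$, then $G$ has a homomorphism to $C_{2p+1}$.
\end{theorem}

The Jaeger--Zhang Conjecture (see \cite{zhang,CL}) predicts that odd girth $4p+1$ suffices for planar graphs. The general bound from \cite{LTWZ} is $6p+1$, and the values $11$, $17$, $23$ were known for $p=2,3,4$ \cite{DP,PS,CL,CLWW}. Theorem~\ref{thm:color} gives $11$, $15$, $19$ in these cases.

\subsection{Organization of the paper}

Section~\ref{sec:similar} describes where the ingredients of our argument come from. The proof of Theorem~\ref{thm:main} occupies the next four sections: Section~\ref{sec:geometry} translates between flows and subtori; Section~\ref{sec:kronecker} proves Theorem~\ref{thm:kronecker}; Section~\ref{sec:producing} applies it to graphs with many spanning trees and proves Theorem~\ref{thm:orient}; and Section~\ref{sec:combining} deals with small even cuts. Colorings are treated in Section~\ref{sec:color} and examples in Section~\ref{sec:examples}. Section~\ref{sec:remarks} lists what our method leaves open.

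\section{Relation to other problems}\label{sec:similar}

\subsection{Planks and isotropic position}

Theorem~\ref{thm:kronecker} says that certain periodic families of slabs cannot cover a translate of $W$, so it is a kind of plank theorem. Its proof has the same two steps as Ball's solution of the plank problem for symmetric bodies \cite{ball}.

The first step optimizes a quadratic form over a discrete set and compares the optimum with its neighbors. This device is due to Bang \cite{bang}, and in our setting it amounts to the standard inequalities for the Voronoi cell of a lattice. The Voronoi cells of the flow and cut lattices of a graph were studied by Bacher, de la Harpe, and Nagnibeda \cite{BHN}.

The second step rescales the coordinates so that an orthogonal projection has a prescribed diagonal. The rescaling that we need is due to Barthe \cite{barthe}; see also Forster \cite{forster}. For graphs it gives the maximum-entropy distribution on spanning trees used by Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi \cite{AGMOS}. We include the short proofs of both steps.

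\subsection{Billiards and zonotopes}

Schoenberg \cite{schoenberg} asked how large a central cube can be avoided by a $k$-dimensional billiard motion in general position inside the unit cube. Henze and Malikiosis \cite{HM} studied the corresponding question about covering radii of lattice zonotopes. The bound conjectured in these works is a special case of our Kronecker theorem.

\begin{corollary}\label{cor:schoenberg}
Let $1\leq k<n$, and let $W\subseteq\R^n$ be a $k$-dimensional subspace whose projection to every set of $k$ coordinates is an isomorphism. Then every point of $\R^n$ has (infimal) $L^\infty$-distance at most $1/2-k/(2n)$ from $W+\Z^n$.
\end{corollary}

\begin{proof}
By Kronecker's Theorem, the closure of $W+\Z^n$ is $W'+\Z^n$ for a rational subspace $W'\supseteq W$. Every set of $n-k$ indices is a base for $W$ and hence contains a base for $W'$. Averaging over all such sets gives a vector $t$ for $W'$ with every $t_i\leq(n-k)/n$. Now apply Theorem~\ref{thm:kronecker}.
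\end{proof}

For $k=1$ this is the easy bound $1/(2n)$ in the Lonely Runner Problem.

\section{Geometry of flows}\label{sec:geometry}

The two lemmas in this section are standard. The first is what makes subtori coming from graphs easier to handle than general subtori.

\begin{lemma}\label{lem:round}
If $f\in[0,1]^E$ and $\partial f\in\Z^V$, then there is some $z\in\{0,1\}^E$ with $\partial z=\partial f$.
\end{lemma}

\begin{proof}
Consider the edges on which $f$ is not an integer. Since $\partial f$ is integral, no vertex has degree $1$ in the subgraph that they form. If there are any such edges, they therefore contain a cycle (possibly a loop). Push flow around this cycle until one of its values reaches $0$ or $1$. This preserves $\partial f$ and reduces the number of non-integer values, so we finish by induction.
\end{proof}

\begin{lemma}\label{lem:dictionary}
For a real number $r\geq 2$, the following are equivalent:
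\begin{enumerate}
\item $G$ has a circular $r$-flow;
\item some $f\in[1/r,1-1/r]^E$ has $\partial f\in\Z^V$;
\item $D(T_G)\leq 1/2-1/r$.
\end{enumerate}
If $r=2+1/p$, then they hold if and only if $G$ has a modulo $(2p+1)$-orientation.
\end{lemma}

\begin{proof}
In terms of the reference orientation, a circular $r$-flow is a vector $g\in\ker\partial$ with $1\leq|g_e|\leq r-1$ for all $e$. Given such a $g$, the point $\pi(g/r)$ witnesses (3). Given (3), some point of $\ker\partial+\Z^E$ lies in $[1/r,1-1/r]^E$, and this gives (2). Given (2), take $z$ from Lemma~\ref{lem:round}; then $g=r(f-z)$ gives (1).

Now put $k=2p+1$ and $r=k/p$, so that the interval in (2) is $[p/k,(p+1)/k]$. If $f$ is as in (2), then $kf-p\mathbf{1}$ lies in $[0,1]^E$ and has integral boundary. By Lemma~\ref{lem:round}, condition (2) is thus equivalent to the existence of $g\in\{p,p+1\}^E$ with $\partial g\equiv 0\pmod k$. Since $p+1\equiv-p\pmod k$ and $p$ is invertible modulo $k$, this congruence says exactly that reversing the edges with $g_e=p+1$ produces a modulo $k$-orientation.
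\end{proof}

The interval in (2) is invariant under $s\mapsto 1-s$, so we may change the reference orientation whenever convenient.

\section{A dimension-free Kronecker theorem}\label{sec:kronecker}

In this section we prove Theorem~\ref{thm:kronecker}. There is nothing to do if $W=\R^n$, so suppose that $W$ has codimension $m\geq 1$. Choose an $m\times n$ integer matrix $A$ with kernel $W$, and call its columns $v_1,\ldots,v_n$. A set $B$ is a base exactly when the submatrix $A_B$ formed by the corresponding columns is square and invertible.

For positive weights $w=(w_1,\ldots,w_n)$, define
$$Q(w):=\sum_{i=1}^n w_iv_iv_i^{\top}\qquad\text{and}\qquad \ell_i(w):=w_i\,v_i^{\top}Q(w)^{-1}v_i.$$
The matrix $Q(w)$ is positive definite because the $v_i$ span $\R^m$.

These quantities describe the projected lattice from Section~\ref{sec:view}. Give $\R^n$ the squared norm $\sum_i x_i^2/w_i$. Then $A$ identifies $W^\perp$ with $\R^m$, equipped with the squared norm $u^\top Q(w)^{-1}u$, and it identifies the projection of $\Z^n$ with $A\Z^n$. The number $\ell_i(w)$ is the factor by which the projection shrinks the squared length of $e_i$.

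We first show that short projections force density, one coordinate at a time.

\begin{lemma}\label{lem:nearest}
For all positive weights $w$ and every $x\in\R^n$, there is some $y\in\R^n$ with $x-y\in W+\Z^n$ and $|y_i|\leq\ell_i(w)/2$ for all $i$.
\end{lemma}

\begin{proof}
Write $Q=Q(w)$. The set $Ax+A\Z^n$ is contained in a translate of $\Z^m$, so it has an element $u$ that minimizes $u^\top Q^{-1}u$. The vectors $u\pm v_i$ belong to the same set. Hence
$$0\leq(u\pm v_i)^\top Q^{-1}(u\pm v_i)-u^\top Q^{-1}u=v_i^\top Q^{-1}v_i\pm 2v_i^\top Q^{-1}u$$
for both signs. It follows that the numbers $y_i:=w_i\,v_i^\top Q^{-1}u$ satisfy $|y_i|\leq\ell_i(w)/2$. Moreover,
$$Ay=\sum_i w_iv_iv_i^\top Q^{-1}u=u.$$
Thus $A(x-y)\in A\Z^n$, which means that $x-y\in W+\Z^n$.
\end{proof}

Next we choose the weights.

\begin{lemma}[\cite{barthe}]\label{lem:weights}
Let $t$ be a convex combination of the indicator vectors of the bases, and let $\varepsilon>0$. Then there are positive weights $w$ with $|\ell_i(w)-t_i|\leq\varepsilon$ for all $i$.
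\end{lemma}

\begin{proof}
For $s\in\R^n$, write $e^s=(e^{s_1},\ldots,e^{s_n})$ and
$$F(s):=\log\det Q(e^s)-\langle t,s\rangle.$$
Differentiating the determinant gives
$$\frac{\partial F}{\partial s_i}=\operatorname{tr}\bigl(Q(e^s)^{-1}e^{s_i}v_iv_i^\top\bigr)-t_i=\ell_i(e^s)-t_i,$$
so we are looking for a point where $F$ has small gradient. By the Cauchy--Binet formula,
$$\det Q(e^s)=\sum_{B}(\det A_B)^2\,e^{\langle\mathbf{1}_B,s\rangle}\geq\max_B e^{\langle\mathbf{1}_B,s\rangle}\geq e^{\langle t,s\rangle},$$
where $B$ ranges over the bases. The first inequality holds because each $\det A_B$ is a nonzero integer, and the second holds by the hypothesis on $t$. Hence $F\geq 0$.

For $\delta>0$, the function $F(s)+\delta\|s\|_2^2$ therefore attains its minimum. At a minimizer we have $\delta\|s\|_2^2\leq F(0)$ and $\nabla F(s)=-2\delta s$, so $\|\nabla F(s)\|_2\leq 2\sqrt{\delta F(0)}$. Take $\delta$ small and $w=e^s$.
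\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kronecker}]
For each $\varepsilon>0$, the two lemmas provide a vector $y$ with $x-y\in W+\Z^n$ and $|y_i|\leq(t_i+\varepsilon)/2$ for all $i$. The set $W+\Z^n=A^{-1}(A\Z^n)$ is closed, so any limit point of these vectors as $\varepsilon\to 0$ has the required properties.
\end{proof}

\section{Producing flows from trees}\label{sec:producing}

The \emph{strength} $\tau(G)$ of a graph with at least two vertices is the minimum, over partitions of $V$ into $j\geq 2$ nonempty parts, of the number of edges between different parts divided by $j-1$. The theorem of Tutte \cite{tutte} and Nash-Williams \cite{NW61} states that, for a natural number $k$, the graph $G$ has $k$ edge-disjoint spanning trees if and only if $\tau(G)\geq k$.

The next proposition is the form of Theorem~\ref{thm:kronecker} that we will use. It is important that the boundary $b$ is arbitrary, since this will allow us to contract subgraphs of high strength.

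\begin{proposition}\label{prop:extend}
Suppose that $\tau(G)\geq\tau>0$, and let $I\subseteq\R$ be a closed interval of length $1/\tau$. For every $b\in\R^V$ with $\sum_v b(v)\in\Z$, there is some $f\in I^E$ with $\partial f-b\in\Z^V$.
\end{proposition}

\begin{proof}
Write $\tau(G)=a/a'$ with natural numbers $a,a'$. Replacing each edge by $a'$ parallel copies gives a graph of strength $a$, which has $a$ edge-disjoint spanning trees. So $G$ has a list of $a$ spanning trees that uses each edge at most $a'$ times. The average $t$ of their indicator vectors satisfies $t_e\leq a'/a\leq 1/\tau$ for all $e$.

The graph $G$ is connected, so $\partial$ maps $\R^E$ onto the space of vectors with sum zero. Two things follow. First, the bases for $W=\ker\partial$ are the spanning trees. Second, after changing one coordinate of $b$ by an integer, we can write $b=\partial g$ for some $g\in\R^E$.

Let $\mu$ be the midpoint of $I$, and apply Theorem~\ref{thm:kronecker} to $x=\mu\mathbf{1}-g$. We obtain $y$ with $|y_e|\leq 1/(2\tau)$ for all $e$ and $\mu\mathbf{1}-g-y\in W+\Z^E$. Then $f=\mu\mathbf{1}-y$ lies in $I^E$, and $\partial f-\partial g\in\Z^V$.
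\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orient}]
We may assume that $G$ has at least two vertices. If $G$ is $2k$-edge-connected, then every partition into $j\geq 2$ parts has at least $kj$ edges between parts, so $G$ has $k$ edge-disjoint spanning trees. In any case, $\tau(G)\geq k$.

Let $d^+(v)$ be the out-degree of $v$ in the reference orientation. The vector $b=(d^+-\beta)/k$ has integer sum, so Proposition~\ref{prop:extend} gives $f\in[0,1/k]^E$ with $\partial(kf)\in d^+-\beta+k\Z^V$. By Lemma~\ref{lem:round}, some $z\in\{0,1\}^E$ has $\partial z\equiv d^+-\beta\pmod k$. Reverse the edges with $z_e=1$. The new out-degree of $v$ is $d^+(v)-\partial z(v)\equiv\beta(v)\pmod k$.
\end{proof}

Taking $k=2p+1$ and $\beta(v)=(p+1)\deg(v)$ already shows that $c(p)\leq 4p+2$.

\section{Assembling the proof}\label{sec:combining}

A graph in Theorem~\ref{thm:main} may have small even cuts, and hence low strength. We remove them by the familiar method of contracting and splitting. To \emph{split off} two edges $vu$ and $vu'$ is to replace them by a single edge $uu'$. The following lemma is a special case of a result of Zhang \cite{zhang}.

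\begin{lemma}\label{lem:split}
Let $\lambda$ be odd, and let $G$ be a loopless graph in which every odd cut has at least $\lambda$ edges. If $v$ has positive even degree, then some pair of edges at $v$ can be split off so that every odd cut still has at least $\lambda$ edges.
\end{lemma}

\begin{proof}
Call a set $S\subseteq V\setminus\{v\}$ \emph{tight} if $d(S)=\lambda$. For any $S\subseteq V\setminus\{v\}$, splitting off $vu$ and $vu'$ lowers $d(S)$ by $2$ if $u,u'\in S$ and leaves it unchanged otherwise. So the pair fails only if some tight set contains both $u$ and $u'$.

Fix an edge $vu$. We claim that if $S,S'$ are tight sets containing $u$, then $S\cup S'$ is tight. The edge $vu$ joins $S\cap S'$ to the complement of $S\cup S'$, so
$$d(S\setminus S')+d(S'\setminus S)\leq d(S)+d(S')-2<2\lambda.$$
Hence the two numbers on the left are not both odd. The parity of $d$ is additive on disjoint unions, so both are even, and $d(S\cap S')$ and $d(S\cup S')$ are both odd. Each of these is then at least $\lambda$, and their sum is at most $d(S)+d(S')=2\lambda$. This proves the claim.

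If every pair containing $vu$ fails, then the claim produces a tight set $S$ that contains all of the neighbors of $v$. But then $d(S\cup\{v\})=\lambda-\deg(v)$ is odd and less than $\lambda$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$\tau:=\frac{\lambda N}{2(N-1)}>1\qquad\text{and}\qquad I:=\left[\frac12-\frac1{2\tau},\ \frac12+\frac1{2\tau}\right].$$
Then $I=[1/r,1-1/r]$ for $r=2\tau/(\tau-1)=2\lambda N/((\lambda-2)N+2)$. By Lemma~\ref{lem:dictionary}, it suffices to prove the following statement: if $H$ is a graph with at most $N$ vertices in which every odd cut has at least $\lambda$ edges, then some $f\in I^{E(H)}$ has integral boundary.

We induct on $|V(H)|+|E(H)|$. Loops can be given the value $1/2$ and isolated vertices can be deleted. So we may assume that $H$ has neither, and that it has $h\geq 2$ vertices.

\emph{Case 1: Some set $U$ of at least two vertices has $e(U)\geq\tau(|U|-1)$.} Choose $U$ minimal. If $U_1,\ldots,U_j$ is a partition of $U$ with $j\geq 2$, then $e(U_i)\leq\tau(|U_i|-1)$ for each $i$. The number of edges between different parts is therefore at least
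$$\tau(|U|-1)-\sum_i\tau(|U_i|-1)=\tau(j-1).$$
Thus the induced subgraph $H[U]$ has strength at least $\tau$.

Delete the edges of $H[U]$ and identify $U$ to a single vertex. Every cut of the resulting graph is a cut of $H$, so the induction hypothesis assigns values in $I$ to the edges outside $H[U]$. Let $f_0$ be this assignment, extended by zero on $H[U]$. Then $\partial f_0(v)\in\Z$ for $v\notin U$, and $\sum_{v\in U}\partial f_0(v)\in\Z$. Proposition~\ref{prop:extend}, applied to $H[U]$ with $b=-\partial f_0|_U$, supplies values in $I$ on the remaining edges that make the boundary integral everywhere.

\emph{Case 2: There is no such set.} Since $h\leq N$, we have
$$|E(H)|<\tau(h-1)\leq\lambda h/2.$$
So some vertex $v$ has degree less than $\lambda$, and the hypothesis on odd cuts forces this degree to be even. Split off edges $vu$ and $vu'$ as in Lemma~\ref{lem:split}, and apply the induction hypothesis. Orient the new edge from $u$ to $u'$, and give its value to both edges of the directed path $u\to v\to u'$. The boundary is unchanged, so this completes the induction.

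Finally, every odd cut of a $(4p+2)$-edge-connected graph has at least $4p+3$ edges, so such a graph has $\phi<2+4/(4p+1)<2+1/p$. For $p\geq 5$, Theorem~\ref{thm:HLWZ} and Lemma~\ref{lem:dictionary} give the matching bound $c(p)\geq 4p+2$.
\end{proof}

\section{Colorings}\label{sec:color}

We now apply Theorem~\ref{thm:kronecker} to the orthogonal complement of the space of flows. Let $W^*\subseteq\R^E$ consist of the vectors $(h(u)-h(v))_{uv\in E}$ for $h\in\R^V$, with each edge taken in its reference orientation. It is immediate from the definitions that
$$D(\pi(W^*))=1/2-1/\chi_c(G).$$
An element of $W^*$ is determined by its values on a maximal forest, and these values can be chosen freely. So the complement of any maximal forest is a base for $W^*$.

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Nash-Williams \cite{NW64} proved that a loopless graph of fractional arboricity at most a natural number $a$ is a union of $a$ forests. Write $\gamma(G)=a/a'$, and apply this theorem after replacing each edge by $a'$ parallel copies. We obtain a list of $a$ forests in $G$ that covers each edge at least $a'$ times.

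Extend each of them to a maximal forest, and let $t$ be the average of the indicator vectors of the complements. Then $t_e\leq 1-1/\gamma(G)$ for all $e$. Theorem~\ref{thm:kronecker} gives $D(\pi(W^*))\leq 1/2-1/(2\gamma(G))$, that is, $\chi_c(G)\leq 2\gamma(G)$.

For the second statement, we may assume that $G$ is a connected plane graph, with dual $G^*$. With dual orientations, $W^*$ is the space of flows on $G^*$, so $\chi_c(G)=\phi(G^*)$. An odd cut of $G^*$ corresponds to an edge-disjoint union of cycles of $G$, at least one of which is odd. It therefore has at least $4p+3$ edges, and Theorem~\ref{thm:main} gives $\chi_c(G)<2+1/p$. (If $G^*$ has only one vertex, then $G$ is a tree and $\chi_c(G)=2$.)
\end{proof}

\section{Calculations for complete graphs}\label{sec:examples}

Complete graphs show that several of our bounds are exact. The following value is known (see Steffen \cite{steffen}), and we include the calculation for convenience.

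\begin{proposition}\label{prop:complete}
For $m\geq 2$, we have $\phi(K_{2m})=2m/(m-1)$.
\end{proposition}

\begin{proof}
The upper bound is Theorem~\ref{thm:main} with $\lambda=2m-1$ and $N=2m$. For the lower bound, take $f$ as in Lemma~\ref{lem:dictionary}(2) and put $y=f-\frac12\mathbf{1}$. All degrees are odd, so $\partial y(v)\in 1/2+\Z$ for every $v$. Choose a set $S$ of $m$ vertices on which $\partial y$ has constant sign. Then
$$\frac m2\leq\Bigl|\sum_{v\in S}\partial y(v)\Bigr|\leq d(S)\max_e|y_e|\leq m^2\left(\frac12-\frac1r\right),$$
which rearranges to $r\geq 2m/(m-1)$.
\end{proof}

So the first inequality in Theorem~\ref{thm:main} is attained for every odd $\lambda$. Next, $K_{4p}$ decomposes into $2p$ spanning paths and has $\phi(K_{4p})>2+1/p$. Hence $k-1$ trees do not suffice in Theorem~\ref{thm:orient} when $k=2p+1$, and also $c(p)\geq 4p$ for every $p$. The inequality $\chi_c\leq 2\gamma$ is an equality for all complete graphs on at least two vertices and for all odd cycles.

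\section{Comments and open problems}\label{sec:remarks}

\begin{enumerate}
\item We have not determined $c(p)$ for $p\leq 4$. Our results and Theorem~\ref{thm:HLWZ} give
$$4\leq c(1)\leq 6,\qquad 8\leq c(2)\leq 10,\qquad 13\leq c(3)\leq 14,\qquad 17\leq c(4)\leq 18.$$
In particular, we do not prove Tutte's $3$-Flow or $5$-Flow Conjecture. Theorem~\ref{thm:HLWZ} shows that any further progress must use the smallness of $p$.

\item For odd $\lambda\geq 3$, the supremum of $\phi$ over graphs whose odd cuts all have at least $\lambda$ edges lies between $2+4/(\lambda-1)$ and $2+4/(\lambda-2)$. What is its exact value?

\item Theorem~\ref{thm:color} reduces the Jaeger--Zhang Conjecture to planar graphs of odd girth exactly $4p+1$. Our proof uses planarity only to pass to the dual graph. Can planarity be used to improve Lemma~\ref{lem:nearest}?

\item The Additive Basis Conjecture of Jaeger, Linial, Payan, and Tarsi \cite{JLPT} predicts that, for a prime $q$, every vector in $\mathbb{F}_q^m$ is a subset sum of the multiset union of any $C(q)$ bases, where $C(q)$ is independent of $m$. Theorem~\ref{thm:orient} is the case of spanning trees, with $C(q)=q$. Theorem~\ref{thm:kronecker} holds for arbitrary integer matrices, but Lemma~\ref{lem:round} does not, and it would be interesting to find a substitute.
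\end{enumerate}

\end{document}
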